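\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\prob}{\mathbb P}
\newcommand{\me}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{{\sf 1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}
{\Large\bf Large deviations for the range of random walks\\[2pt]
indexed by random trees}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\centerline{\bf\small Abstract}
\begin{quote}{\small
Run a random walk on $\Z^d$ along the branches of a critical Galton-Watson
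tree with $n$ vertices. We find the exact exponential rate of the probability
that it visits few sites. In every dimension we prove the tree analogue of the
Donsker-Varadhan theorem, with speed $n^{d/(d+4)}$ and a constant given by an
ordinary differential equation. For $d\ge5$ we prove the analogue of the
``Swiss cheese'' theorem of van den Berg, Bolthausen and den Hollander, with
speed $n^{(d-4)/d}$. Both results rest on a large deviation principle for the
rescaled empirical measure, in which the classical Dirichlet form is replaced
by the functional $\int(\Delta f)^2/f$.}
\end{quote}
\medskip

\noindent{\it Keywords:} Tree-indexed random walk, critical branching random
walk, range, random traps, multitype Galton-Watson tree, large deviation
principle, rearrangement inequality.

\section{Introduction}

The number of distinct sites visited by a random walk on $\Z^d$ is the subject
of two central theorems of large deviation theory. Donsker and Varadhan
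\cite{DV79} found the exact exponential decay of its Laplace transform, which
is the annealed probability of survival among random traps. Van den Berg,
Bolthausen and den Hollander \cite{BBH01} found the exact cost of reducing it
by a constant factor; they treat the Wiener sausage, and the lattice case is
in \cite{Ph11}. See \cite{Bo90} for scales between these two. In each case the
answer is a variational problem for the Dirichlet form
$\int|\nabla\sqrt f|^2$ of the occupation density $f$.

Much less is known when time is replaced by a critical Galton-Watson tree with
$n$ vertices. Le Gall and Lin \cite{LL15,LL16} determined the typical size of
the range. It is of order $n^{d/4}$ for $d\le3$ and of order $n$ for $d\ge5$,
with a logarithmic correction for $d=4$. How unlikely is a much smaller range?
What is the chance that the whole tree avoids a field of traps? Which
functional takes the place of the Dirichlet form?

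In this paper we prove tree versions of both classical theorems, with exact
constants. The functional turns out to be a multiple of $\int(\Delta f)^2/f$,
and holding the tree in a region of diameter $R$ has a cost of order $n/R^4$.

The closest earlier results concern local times of critical branching random
walk. Angel, Hutchcroft and J\'arai \cite{AHJ21} found the order of the tail
of the local time at a point. For $d\ge5$, Asselah, Schapira and Sousi
\cite{ASS23} bound the tail of the time spent in a union of balls in terms of
branching capacity, and Asselah and Schapira \cite{AS24} obtain the stretched
exponential tail of the intersection of two ranges in high dimensions. These
estimates leave a multiplicative constant in the exponent undetermined. For one
integrable model with $d=1$, the generating function of trees confined to an
interval was computed in \cite{BDG03}. The opposite regime, in which the tree
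is unusually spread out, is studied in \cite{DZ96}. We know of no earlier
determination of the limits found here in any dimension $d\ge2$.

Our starting point is an idea of Dembo, M\"orters and Sheffield \cite{DMS05},
who studied tree-indexed Markov chains with a fixed finite state space. On a
tree, the two marginals of the empirical pair measure need not agree. A
mismatch can be absorbed by letting the mean number of children depend on the
state, in such a way that the target measure is \emph{shift-invariant} for a
critical multitype Galton-Watson tree. The price is the relative entropy of
the offspring laws. We use this with lattice sites as types. At spatial scale
$R$, a drift in the steps would cost order $R^{-2}$ per vertex, whereas this
change in the branching costs only order $R^{-4}$.

Three difficulties prevent us from simply applying the theorems of
\cite{DMS05}. The number of types grows with $n$, so the size of the tilted
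tree needs quantitative control. The range may be spread over distant clumps,
which we handle by a rearrangement inequality. Finally, the size of the range
is not a continuous function of the empirical measure. Here we borrow from
\cite{Bo90,BBH01} the idea of cutting the process into mesoscopic pieces and
using concentration, and we carry it out with martingales.

Section~\ref{statement} contains the results and Section~\ref{proofs} their
proofs.

\section{Statement of the results}\label{statement}

Let $p$ be a law on $\{0,1,\ldots\}$ with mean one, variance $\sigma^2>0$, and
$\sum_lp(l)e^{\theta l}<\infty$ for some $\theta>0$. Let $q$ be a symmetric
law on $\Z^d$ whose support is finite and generates $\Z^d$, and whose
covariance matrix is $\alpha$ times the identity. Simple random walk is the
main example, with $\alpha=1/d$.

Let $T$ be a Galton-Watson tree with offspring law $p$, root $\rho$, and $|T|$
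vertices. The \emph{tree-indexed walk} $X:T\to\Z^d$ has $X(\rho)=0$ and, given
$T$, independent increments of law $q$ along the edges. Its \emph{range} is
$\cR=\{X(v):v\in T\}$. Call $n$ \emph{admissible} if $\prob\{|T|=n\}>0$. We
write $\prob_n$ for the joint law of tree and walk given $|T|=n$, and take all
limits along admissible $n$.

We begin with the empirical measure. Let $R=R_n$ be a scale such that
\begin{equation}\label{scale}
R\to\infty\quad\mbox{and}\quad R^4\le n^{1-5\eta}\ \mbox{ for some fixed }
\eta>0\mbox{ and all large }n,
\end{equation}
and put
$$a_n=\frac n{R^4},\qquad L_X=\frac1{|T|}\sum_{v\in T}\delta_{X(v)/R}.$$
Let $\cM$ be the compact space of measures on $\R^d$ of mass at most one, with
the vague topology, and write $\la u,\mu\ra=\int u\,d\mu$. Define
\begin{equation}\label{Idef}
\cA u=\frac\alpha2\Delta u+\frac{\sigma^2}2u^2,\qquad
I(\mu)=\sup_{u\in C_c^\infty(\R^d)}\la-\cA u,\mu\ra .
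\end{equation}
By Lemma~\ref{rate} below, a measure with $I(\mu)<\infty$ has a density $f$,
and then
$$I(\mu)=I(f)=\frac{\alpha^2}{8\sigma^2}\int_{\{f>0\}}\frac{(\Delta f)^2}f\,dx.$$

\begin{theorem}\label{ldp}
Let $d\ge1$ and assume \eqref{scale}. Under $\prob_n$ the measures $L_X$ obey
a large deviation principle in $\cM$, at speed $a_n$, with rate function $I$.
\end{theorem}

\noindent{\bf Remarks:}

\noindent$\bullet$ Let $I_p$ be the Cram\'er rate function of $p$. For a pair
measure with first marginal $\nu$ and unchanged steps, the rate in
\cite[Theorem 2.1]{DMS05} is $\sum_x\pi(x)I_p(\nu(x)/\pi(x))$, where
$\pi=q*\nu$. If $\nu$ is proportional to $f(\cdot/R)$, the leading term of
this sum is $R^{-4}I(f)$, see Lemma~\ref{tilt}.

\noindent$\bullet$ The operator $\cA$ is the one in the log-Laplace equation
of super-Brownian motion.
\medskip

We now turn to the range. Let $\omega_d$ be the volume of the unit ball. Let
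$r_d$ be the supremum, over all initial values $u(0)\in\R$, of the length of
the interval of existence of the solution of
\begin{equation}\label{ode}
u''(r)+\frac{d-1}r\,u'(r)+u(r)^2+1=0,\quad r>0,\qquad u'(0)=0.
\end{equation}
We shall see that $0<r_d<\infty$. Put
$$\chi=\frac{\alpha^2}{2\sigma^2}\,r_d^4\,\omega_d^{4/d}.$$

\begin{theorem}\label{ball}
Let $d\ge1$. Suppose that $b_n\to\infty$, $b_n/n\to0$, and
$b_n\le n^{d/4-\gamma}$ for some $\gamma>0$ and all large $n$. Then
$$\lim_{n\to\infty}\frac{b_n^{4/d}}n\log\prob_n\{|\cR|\le b_n\}=-\chi.$$
\end{theorem}

\begin{cor}\label{dv}
For every $d\ge1$ and $\theta>0$,
$$\lim_{n\to\infty}n^{-d/(d+4)}\log\me_n\big\{e^{-\theta|\cR|}\big\}
=-\frac{d+4}4\,\theta^{4/(d+4)}\Big(\frac{4\chi}d\Big)^{d/(d+4)}.$$
\end{cor}

For $d\ge5$, Theorem~\ref{ball} covers every sequence with $1\ll b_n\ll n$.
For $d\le4$ it does not cover values within a factor $n^{o(1)}$ of the typical
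size.
\medskip

\noindent{\bf Examples:}

\noindent$\bullet$ Let each site be a trap with probability $1-e^{-\theta}$,
independently. Corollary~\ref{dv} gives the annealed probability that no
vertex of the tree lands on a trap.

\noindent$\bullet$ Let $d=1$, $p(l)=2^{-l-1}$, and let $q$ be uniform on
$\{-1,0,1\}$. This is the model of \cite{BDG03}. By the
Cori-Vauquelin-Schaeffer bijection, see \cite{CS04}, $|\cR|$ has the law of the
largest distance from the marked vertex in a uniform rooted and pointed planar
quadrangulation with $n-1$ faces. Theorem~\ref{ball} gives its lower tail, with
$\chi=16r_1^4/9$.\hfill$\diamond$
\medskip

Our last result concerns a range of linear size. Write $|v|$ for the generation
of $v$, and let
\begin{equation}\label{kappa}
\kappa=\lim_{k\to\infty}\frac1k\,\me\big|\{X(v):1\le|v|\le k\}\big|,
\end{equation}
where the tree is not conditioned. The limit exists, and lies in $(0,1]$ if
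$d\ge5$, see Lemma~\ref{green}. For $0<b<\kappa$ define
\begin{equation}\label{Jdef}
J(b)=\inf\Big\{I(f):\ f\ge0,\ \int f\,dx=1,\
\int\big(1-e^{-\kappa f}\big)\,dx\le b\Big\}.
\end{equation}

\begin{theorem}\label{cheese}
Let $d\ge5$. The function $J$ is finite, positive and continuous on
$(0,\kappa)$, and for every $b$ in this interval,
$$\lim_{n\to\infty}n^{-(d-4)/d}\log\prob_n\{|\cR|\le bn\}=-J(b).$$
\end{theorem}

Together with Lemma~\ref{compare}, this shows that $|\cR|/n\to\kappa$ in
probability. So $\kappa$ is the constant in the law of large numbers of
\cite{LL16}, and the theorem covers all downward deviations of linear order.

The proofs are arranged as follows. Section~\ref{s-prelim} collects facts on
small trees and on $I$. Sections~\ref{s-upper} and~\ref{s-lower} prove the two
bounds of Theorem~\ref{ldp}, each in a stronger form needed later.
Section~\ref{s-compare} compares the range with the empirical measure.
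Theorems~\ref{ball} and~\ref{cheese} are deduced in Sections~\ref{s-ball}
and~\ref{s-cheese}.

\section{Proof of the large deviation results}\label{proofs}

The letters $c,C$ denote positive constants that do not depend on $n$ and may
change from line to line. Inequalities are meant for large $n$. We write $q_j$
for the $j$-fold convolution of $q$, $Q\phi=q*\phi$, and $H(\cdot\,\|\,\cdot)$
for relative entropy. Balls are centred at the origin.

\subsection{On small trees and the rate function}\label{s-prelim}

We use three known facts. First, let $\mathfrak d$ be the greatest common
divisor of the support of $p$. Admissible integers are $1$ modulo
$\mathfrak d$, all large such integers are admissible, and
$\prob\{|T|=n\}\asymp n^{-3/2}$ for admissible $n$, see \cite{Ja12}. Second,
generation $j$ is nonempty with probability of order $1/j$, see \cite{AN72}.
Third, under $\prob_n$ the height exceeds $h$ with probability at most
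$Ce^{-ch^2/n}$, see \cite{ADJ13}. Since $a_n\ge n^{5\eta}$, polynomial factors
in $n$ do not affect rates at speed $a_n$.

\begin{lemma}\label{small}
Fix $\delta>0$. Call $(T,X)$ \emph{small} if $|T|\le R^{4-\eta}$ and
$|X(v)|\le\delta R$ for all $v$. The following events have probability at
least $R^{-C}$, uniformly in $y\in\Z^d$ with $|y|\le R^{1-\eta}$ and in
admissible $s\le R^{4-\eta}$:
\begin{itemize}
\item[(i)] $(T,X)$ is small and has a leaf $v\ne\rho$ with $X(v)=y$;
\item[(ii)] $(T,X)$ is small and $|T|=s$.
\end{itemize}
\end{lemma}

\begin{proof}
The probability that $|T|\le R^{4-\eta}$ and the height exceeds
$R^{2-\eta/4}$ is at most $C\exp(-cR^{\eta/2})$. For a tree within both
bounds, Hoeffding's inequality shows that some $|X(v)|$ exceeds $\delta R$
with probability at most $CR^4\exp(-cR^{\eta/4})$. So we may ignore the spatial
restriction, and (ii) follows.

Let $r=\lceil R^{1-\eta}\rceil$. The local central limit theorem gives
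$j\in\{r^2,r^2+1\}$ with $q_j(y)\ge cr^{-d}$. Generation $j$ contains a leaf
with probability at least $cp(0)r^{-2}$, whereas
$\prob\{|T|>R^{4-\eta}\}\le CR^{-2+\eta/2}=o(r^{-2})$. Given $T$, the first
such leaf is at $y$ with probability $q_j(y)$. This proves (i).
\end{proof}

By \eqref{Idef}, $I$ is convex, lower semicontinuous, homogeneous of degree
one and translation invariant. Hence it is subadditive, and convolution with a
probability measure does not increase it. The dilation
$f_\tau=\tau f(\tau^{1/d}\,\cdot)$ satisfies $I(f_\tau)=\tau^{4/d}I(f)$.

\begin{lemma}\label{rate}
Let $\mu\in\cM$. Then $I(\mu)<\infty$ if and only if $\Delta\mu=\phi\mu$, in
the sense of distributions, for some $\phi\in L^2(\mu)$. In this case
$I(\mu)=\frac{\alpha^2}{8\sigma^2}\la\phi^2,\mu\ra$, and the following hold.
\begin{itemize}
\item[(i)] $\mu$ has a density $f$, and
$\int(f-D)_+\le CD^{-2/d}\sqrt{I(\mu)}$ for all $D>0$.
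\item[(ii)] There are continuous, compactly supported probability densities
$f_j$ with $f_j\to\mu$ vaguely and $\limsup I(f_j)\le I(\mu)$. If $\mu$ has
mass one, the convergence can be taken in $L^1$.
\end{itemize}
\end{lemma}

\begin{proof}
The supremum in \eqref{Idef} is finite exactly when
$u\mapsto\la\Delta u,\mu\ra$ is bounded for the norm of $L^2(\mu)$. The first
assertions follow from the Riesz representation theorem by completing the
square. In particular, $(1-|x|^2)_+^8$ has finite rate.

The heat kernel $g_t\le t^{-d/2}$ satisfies
$\mu*g_t-\mu=\frac12\int_0^tg_s*\Delta\mu\,ds$. The total variation of this
measure is at most $Ct\sqrt{I(\mu)}$. Letting $t\downarrow0$ gives a density,
and $t=D^{-2/d}$ gives (i).

For (ii), any missing mass can be added as a widely dilated multiple of
$(1-|x|^2)_+^8$, at arbitrarily small cost. So let $\mu$ have mass one.
Convolve it with a concentrated dilation of the density
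$c\exp(-\sqrt{1+|x|^2})$. This gives a smooth positive $f$, close to $\mu$ in
$L^1$, with $|\nabla f|\le Cf$ and $I(f)\le I(\mu)$. Take
$\varphi\in C_c^\infty$ with $0\le\varphi\le1=\varphi(0)$, and put
$\varphi_j=\varphi(\cdot/j)$. Then
$$|\Delta(\varphi_j^4f)-\varphi_j^4\Delta f|\le Cj^{-1}\varphi_j^2f,$$
so $I(\varphi_j^4f)^{1/2}\le I(f)^{1/2}+C/j$. It remains to normalise.
\end{proof}

\subsection{Proof of the upper bound in Theorem~\ref{ldp}}\label{s-upper}

As in \cite[Section 3.2]{DMS05}, we use the fact that a tilted multitype tree
has total mass at most one.

\begin{lemma}\label{moment}
If $u$ and its derivatives up to order three are bounded by a fixed constant,
then, uniformly in such $u$,
$$\me_n\big\{\exp\big(a_n\la-\cA u,L_X\ra\big)\big\}\le e^{o(a_n)}.$$
\end{lemma}

\begin{proof}
Put $z(x)=1+R^{-2}u(x/R)$. Taylor expansion of $u$ and of the generating
function of $p$ gives
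$$\sum_lp(l)\,(Qz(x))^l=z(x)+R^{-4}\cA u(x/R)+O(R^{-5}).$$
So, with $U(x)=-R^{-4}\cA u(x/R)-CR^{-5}$, the offspring kernel
$$\tilde{\mathbb Q}\{l,x_1,\ldots,x_l\,|\,x\}
=\frac{e^{U(x)}}{z(x)}\,p(l)\prod_{i=1}^lq(x_i-x)z(x_i)$$
has mass at most one for each $x$. In the product of these weights over a
finite tree, all factors $z$ cancel except that of the root. Summing over
finite trees gives $\me\{\exp\sum_vU(X(v))\}\le z(0)\le2$. Now restrict to
$\{|T|=n\}$ and divide by the probability of this event.
\end{proof}

Let $\mu\in\cM$ and $y<I(\mu)$. Some $u\in C_c^\infty$ satisfies
$\la-\cA u,\cdot\ra>y$ on a neighbourhood of $\mu$. By Lemma~\ref{moment},
$L_X$ lies in this neighbourhood with probability at most $e^{-(y-o(1))a_n}$.
Closed subsets of $\cM$ are compact, so a finite cover proves the upper bound.

We also need a bound that is uniform over test functions with scattered
support. Two standard tools enter. The minimax theorem \cite{Fa53} allows us to
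exchange $\min$ and $\sup$ for a function that is convex and lower
semicontinuous on a compact convex set in the first variable, and concave on a
convex set in the second. The inequality of Brascamp, Lieb and Luttinger
\cite{BLL74} states that, for nonnegative $\phi_i$ on $\R^d$ and real $c_{ij}$,
the integral $\int\prod_i\phi_i(\sum_jc_{ij}y_j)\prod_jdy_j$ does not decrease
when every $\phi_i$ is replaced by its symmetric decreasing rearrangement.

\begin{lemma}\label{uniform}
Let $W\ge0$ be bounded, upper semicontinuous, compactly supported and a
non-increasing function of $|x|$. Let $\mathcal V$ be the set of measurable
$V\ge0$ with ${\rm Leb}\{V>y\}\le{\rm Leb}\{W>y\}$ for all $y\ge0$. For any
probability density $g\in C_c^\infty$ and any $t\in\R$,
$$\limsup_{n\to\infty}\frac1{a_n}\log\sup_{V\in\mathcal V}
\prob_n\{\la V*g,L_X\ra\ge t\}\le-\inf\{I(\mu):\mu\in\cM,\ \la W,\mu\ra\ge t\}.$$
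\end{lemma}

\begin{proof}
The infimum equals
$$\min_{\mu\in\cM}\ \sup_{\theta\ge0,\,u\in C_c^\infty}
\big\{\theta t-\la\theta W+\cA u,\mu\ra\big\}.$$
Let $y$ be smaller than this. By the minimax theorem there are $\theta,u$ for
which the expression in braces exceeds $y$ for all $\mu$. Taking $\mu=0$ and
$\mu=\delta_x$, we get
$$\lambda:=\theta t-y>0,\qquad \theta W+\cA u\le\lambda\ \mbox{ on }\R^d.$$
Define $a>0$ by $\sigma^2a^2/2=\lambda$. At a minimum of $u$ we have
$\Delta u\ge0$, and so $u^2\le a^2$. Hence $w=u+a$ is nonnegative, and
$$\big(\sigma^2a-\tfrac\alpha2\Delta\big)w\ge\tfrac{\sigma^2}2w^2+\theta W.$$
The inverse of the operator on the left is convolution with an integrable
kernel $G$. This kernel is a mixture of Gaussians, so it is symmetric
decreasing. Thus $w\ge G*(\frac{\sigma^2}2w^2+\theta W)$.

For $V\in\mathcal V$ define an increasing sequence by $w_0^V=0$ and
$$w^V_{j+1}=G*\big(\tfrac{\sigma^2}2(w^V_j)^2+\theta V\big).$$
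By induction, $w_j^W\le w$. Expanding the recursion writes $w_j^V(x)$ as a
finite positive combination of integrals of products of factors $G(x-y_i)$,
$G(y_i-y_{i'})$ and $V(y_i)$. The rearrangement inequality therefore gives
$$w_j^V(x)\le w_j^W(0)\le w(0).$$
So the limit $w^V$ is bounded by $w(0)$ and solves
$(\sigma^2a-\frac\alpha2\Delta)w^V=\frac{\sigma^2}2(w^V)^2+\theta V$ in the
sense of distributions. Convolve with $g$ and use Jensen's inequality. The
function $u^V=w^V*g-a$ then satisfies $\theta V*g+\cA u^V\le\lambda$, and it
and its derivatives are bounded uniformly in $V$. On the event
$\{\la V*g,L_X\ra\ge t\}$ we have $\la-\cA u^V,L_X\ra\ge y$.
Lemma~\ref{moment} completes the proof.
\end{proof}

\subsection{Proof of the lower bound in Theorem~\ref{ldp}}\label{s-lower}

Call a probability density $f\in C^3(\R^d)$ \emph{regular of radius} $\varrho$
if it is positive on $\{|x|<\varrho\}$ and is a multiple of
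$(\varrho^2-|x|^2)_+^8$ outside some smaller ball. Fix such an $f$ and put
$$f_R(x)=f(x/R),\qquad\nu=f_R\Big/\sum_xf_R(x),\qquad\pi=Q\nu,\qquad
m=\nu/\pi\ \mbox{ on }\ \mathcal X=\{\pi>0\}.$$
Giving a vertex at $x$ a mean number $m(x)$ of children makes $\pi$
shift-invariant. To control the size of the tree we make it slightly
subcritical, and set
$$M=n^{1/2-\eta},\qquad\tilde m=(1-M^{-1})\,m.$$
Note that $M^{-1}=o(R^{-2})$. If $\tilde m(x)\ge1/2$, let $p_x$ be the
exponential tilt of $p$ with mean $\tilde m(x)$. Otherwise let $p_x$ be the
mixture, with mean $\tilde m(x)$, of $\delta_0$ and the tilt of mean $1/2$.
Part (i) of the next lemma shows that these laws exist and have uniformly
bounded second moments. They also satisfy $p_x[2,\infty)\ge c\,\tilde m(x)$.

\begin{lemma}\label{tilt}
The support of $\nu$ lies in $\mathcal X$, and
\begin{itemize}
\item[(i)] $m\le1-\frac12R^{-2}+CR^{-2}f_R$ on $\mathcal X$;
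\item[(ii)] $\sum_x\pi(x)H(p_x\,\|\,p)\le(I(f)+o(1))R^{-4}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $w=\varrho^2-|x/R|^2$ and let $w_0>0$ be a small constant. Uniformly on
$\{w\ge w_0\}$, where $f_R$ is bounded below, Taylor expansion gives
\begin{equation}\label{taylor}
m(x)=1-\frac\alpha{2R^2}\frac{\Delta f}f(x/R)+o(R^{-2}),
\end{equation}
and the same holds for $\tilde m$. If $0<w<w_0$, one step of the walk changes
$w$ by a random amount $Y$ with $\me Y=-d\alpha R^{-2}$ and
$\me Y_+^2\ge cR^{-2}$. Since $(w+Y)_+^8\ge w^8+8w^7Y+28w^6Y_+^2$, we get
$$Qf_R\ge f_R\,\big(1-Cw^{-1}R^{-2}+cw^{-2}R^{-2}\big)\ge f_R\,(1+R^{-2})$$
when $w_0$ is small. Where $w\le0$ we have $m=0$. This proves the first
assertion and (i).

We have $H(p_x\,\|\,p)\le C(\tilde m(x)-1)^2$, and
$H(p_x\,\|\,p)\sim(\tilde m(x)-1)^2/(2\sigma^2)$ as $\tilde m(x)\to1$. By
\eqref{taylor}, the sites with $w\ge w_0$ contribute at most
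$(I(f)+o(1))R^{-4}$ to the sum in (ii). If $R^{-1}\le w<w_0$, then
$|Qf_R-f_R|\le CR^{-2}w^6$, and so $(m-1)^2Qf_R\le CR^{-4}w^4$. If $w<R^{-1}$,
then $Qf_R\le CR^{-8}$. As $\sum f_R\sim R^d$ and $|\mathcal X|\le CR^d$, these
two regions contribute at most $(Cw_0^4+o(1))R^{-4}$. Let $w_0\downarrow0$.
\end{proof}

Let $\tilde\prob$ be the law of the multitype Galton-Watson tree in which the
position of the root has law $\pi$, a vertex at $x$ has offspring law $p_x$,
and the steps have law $q$. All positions lie in $\mathcal X$. For any
function $\phi$ we have $\la\tilde mQ\phi,\pi\ra=(1-M^{-1})\la\phi,\pi\ra$.
Summing over generations gives
\begin{equation}\label{mean}
\tilde\me\sum_v\phi(X(v))=M\la\phi,\pi\ra .
\end{equation}

\begin{lemma}\label{size}
The event $E=\{n^{1-3\eta}\le|T|\le n^{1-\eta}\}$ satisfies
$\tilde\me\{|T|\1_{E^c}\}=o(M)$.
\end{lemma}

\begin{proof}
The positive operator $mQ$ fixes $f_R$. Iterating Lemma~\ref{tilt}(i) gives
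$(mQ)^j1\le1+2Cf_R$ for all $j$. Hence the expected size of the tilted tree is
at most $CM$, wherever it starts. Classifying pairs of vertices by their last
common ancestor, we obtain $\tilde\me|T|^2\le CM^2\,\tilde\me|T|=CM^3$. So
trees larger than $n^{1-\eta}$ contribute at most $CM^3n^{\eta-1}=o(M)$.

For $s\ge1$ let $w(x)=\tilde\me\{1-e^{-|T|/s}\,|\,X(\rho)=x\}$. Use the
branching property and the inequality $(1-y)^l\ge1-ly+y^2\1_{\{l\ge2\}}$, valid
for $0\le y\le1$. This gives
$$w\le s^{-1}+\tilde m\,Qw-c\,\tilde m\,(Qw)^2.$$
Sum against $\pi$. Since $\la\tilde mQw,\pi\ra\le\la w,\pi\ra$, we find
$\la\tilde m(Qw)^2,\pi\ra\le C/s$. The same display and the Cauchy-Schwarz
inequality now give $\la w,\pi\ra\le Cs^{-1/2}$. Thus
$\tilde\me\min(|T|,s)\le C\sqrt s$, which is $o(M)$ for $s=n^{1-3\eta}$.
\end{proof}

In view of Lemma~\ref{rate}(ii), the next lemma implies the lower bound in
Theorem~\ref{ldp}.

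\begin{lemma}\label{lower}
Let $\mu$ be a probability measure whose support is a compact subset of an open
ball $B$. For every neighbourhood $O$ of $\mu$ in the weak topology,
$$\liminf_{n\to\infty}\frac1{a_n}\log\prob_n\{L_X\in O,\ \cR\subset RB\}\ge-I(\mu).$$
\end{lemma}

\begin{proof}
Mollify $\mu$ and mix it with a small multiple of $(\varrho^2-|x|^2)_+^8$,
where $\varrho$ is slightly less than the radius of $B$. By convexity of $I$,
this reduces the claim to a regular density $f$ of radius $\varrho$. We first
build a forest with the right empirical measure, and then join it into one
tree.

\emph{The forest.} Let $\hat\prob=\tilde\prob\{\,\cdot\,|\,E\}$ and
$t=\hat\me|T|$. By \eqref{mean} and Lemma~\ref{size} we have
$t\sim M/\tilde\prob(E)$ and, for bounded continuous $V$,
\begin{equation}\label{hatmean}
\hat\me\sum_vV(X(v)/R)=t\Big(\int Vf\,dx+o(1)\Big).
\end{equation}
Let $\prob^\pi$ be the untilted law with the root placed according to $\pi$.
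The function $\Lambda=\log(d\tilde\prob/d\prob^\pi)$ is a sum over vertices.
By \eqref{mean}, $\tilde\me\Lambda=M\sum_x\pi(x)H(p_x\,\|\,p)$. Also
$\Lambda\ge1-e^{-\Lambda}$, so
$\tilde\me\{\Lambda\1_{E^c}\}\ge-\tilde\prob(E)$. Hence
$$H(\hat\prob\,\|\,\prob^\pi)\le\frac{\tilde\me\Lambda}{\tilde\prob(E)}+1
+\log\frac1{\tilde\prob(E)}\le tR^{-4}(I(f)+o(1)).$$
In the last step we used Lemma~\ref{tilt}(ii), $\tilde\prob(E)\ge1/n$ and
$tR^{-4}\ge n^{2\eta}$.

Take $K=\lfloor(n-2n^{1-\eta/3})/t\rfloor\le n^{3\eta}$ independent trees of
law $\hat\prob$. The sum of a bounded function over all their vertices has
variance at most $CKtn^{1-\eta}\le Cn^{2-\eta}$. By \eqref{hatmean} and
Chebyshev's inequality, the following event $\mathcal G$ has probability
tending to one. All positions lie in $\mathcal X$; the total size is between
$n-3n^{1-\eta/3}$ and $n-n^{1-\eta/3}$; and the rescaled empirical measure of
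the forest lies in a prescribed weak neighbourhood of $f$. The entropy
inequality
$$\hat\prob^{\otimes K}(\mathcal G)\,\log\frac1{(\prob^\pi)^{\otimes K}(\mathcal G)}
\le KH(\hat\prob\,\|\,\prob^\pi)+\log2$$
shows that $K$ untilted trees satisfy $\mathcal G$ with probability at least
\begin{equation}\label{forest}
\exp\big(-(I(f)+o(1))a_n\big).
\end{equation}
By averaging, this remains true for some deterministic root positions
$x_1,\ldots,x_K\in\mathcal X$.

\emph{Joining the trees.} To \emph{graft} a tree is to identify its root with a
leaf of another tree at the same position. The probability of the result is the
product of the two probabilities divided by $p(0)$, so it is at least this
product. Use Lemma~\ref{small} with $\delta$ so small that $\varrho+2\delta$ is
less than the radius of $B$. Any two points of $\mathcal X$ can be joined by
successively grafting at most $CR^\eta$ small trees as in part (i), rooted at
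lattice points next to the segment between the two points. Given a forest in
$\mathcal G$, join $0$ to $x_1$ in this way and graft the first tree. Join its
first leaf to $x_2$, graft the second tree, and so on. The small trees have at
most $CKR^4\le Cn^{1-2\eta}$ vertices in total. So the result has size $n-D$,
where $\frac12n^{1-\eta/3}\le D\le4n^{1-\eta/3}$ and $\mathfrak d$ divides $D$.

To add the missing vertices, fix a tree of height two and positive probability
that has two leaves at the position of its root. Put
$K'=\lceil2D/R^{4-\eta}\rceil$. Grafting $K'$ copies of this tree produces at
least $K'$ leaves at one site of $\mathcal X$. On $K'$ of them graft small
trees as in part (ii), of nearly equal admissible sizes, so that the total size
is exactly $n$. This is possible since $D/K'\to\infty$ and
$D/K'\le\frac12R^{4-\eta}$.

The final tree has its range in $RB$. Only $o(n)$ of its vertices are not in
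the forest, so $L_X\in O$ if the neighbourhood in $\mathcal G$ is small enough.
As $R^\eta\le n^{\eta/4}$, the number of pieces is at most
$$K''=C\big(n^{4\eta}+n^{-\eta/12}a_n\big)=o(a_n/\log n).$$
Sum over the choices of the auxiliary pieces, one after another. By
Lemma~\ref{small} they contribute a factor of at least $R^{-CK''}$. The
sequence of pieces can be recovered from the final tree and the list of their
roots, so each tree is counted at most $(n+1)^{K''}$ times. Neither factor
changes the rate in \eqref{forest}.
\end{proof}

\subsection{On the range and the empirical measure}\label{s-compare}

A \emph{block} consists of generations $1$ to $k$ of the unconditioned process.
Let $Z(x)$ be the number of its vertices at $x$, and put
$$Z=\sum_xZ(x),\qquad G_k(x)=\me Z(x)=\sum_{j=1}^kq_j(x),\qquad
h_k(x)=\prob\{Z(x)>0\}.$$
Let $\Gamma_k=\sum_{j=0}^{2k}(j+1)q_j(0)$. This is $O(k^{2-d/2})$ for $d\le3$,
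$O(\log k)$ for $d=4$, and bounded for $d\ge5$. Classifying pairs of vertices
by their last common ancestor gives
\begin{equation}\label{second}
\sum_xh_k(x)^2\le\sum_xG_k(x)^2\le\Gamma_k,\qquad
\sum_x\me Z(x)^2\le Ck\Gamma_k.
\end{equation}

\begin{lemma}\label{green}
We have $\|G_k-G_k(\cdot+y)\|_1\le C|y|\sqrt k$. The limit \eqref{kappa}
exists, and $\|h_k-\kappa G_k\|_1=o(k)$. If $d\ge5$, then $0<\kappa\le1$.
\end{lemma}

\begin{proof}
The two-step walk is aperiodic on the lattice it generates. For fixed $y$ in
that lattice we therefore have $\|q_j-q_j(\cdot+y)\|_1\le Cj^{-1/2}$, see
\cite[Section 2.4]{LL10}. If $q(y)>0$, conditioning on one step gives
$\|q_j-q_{j+1}(\cdot+y)\|_1\le Cj^{-1/2}$. Summing over $j$ proves the first
claim for such $y$, and the triangle inequality extends it to all $y$.

A union bound gives $h_{k+j}\le h_k+q_k*h_j$. So $\|h_k\|_1$ is subadditive,
and $\|h_k\|_1/k$ converges to its infimum $\kappa\le1$. Cut the generations
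into consecutive groups of $j$, and average the union bound over the $j$
possible offsets. This gives
$$h_k\le G_j+j^{-1}(\delta_0+G_k)*h_j.$$
For fixed $j$, the right side is within $O(\sqrt k)$ of $j^{-1}\|h_j\|_1G_k$ in
$\ell^1$. Since $j$ is arbitrary, $\|(h_k-\kappa G_k)_+\|_1=o(k)$. As also
$\sum_x(h_k-\kappa G_k)(x)=o(k)$, the second claim follows. Finally, the
Cauchy-Schwarz inequality and \eqref{second} give
$k^2\le Ck\Gamma_k\|h_k\|_1$, so $\kappa>0$ for $d\ge5$.
\end{proof}

List the vertices whose generation is a multiple of $k$ in breadth-first order.
Let $N$ be their number and $Y_1,\ldots,Y_N$ their positions. The next $k$
generations below the $i$-th vertex form a block translated by $Y_i$. For $i>N$
add independent blocks with $Y_i=0$. Under $\prob$ the untranslated blocks are
independent and identically distributed. If $\cF_i$ is generated by the first
$i$ blocks, then $Y_i$ is $\cF_{i-1}$-measurable. Write $Z_i(x)$ for the number
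of vertices of the $i$-th translated block at $x$, and $Z_i$ for its size. Let
$\cR_i$ be the set of sites visited by the first $i$ blocks, so that
$\cR=\cR_N\cup\{0\}$.

\begin{lemma}\label{conc}
Let $\xi_i$ be $\cF_i$-measurable with $0\le\xi_i\le Z_i$. There is $c>0$,
depending only on $p$, such that for $0<\delta<1$,
$$\prob\Big\{\max_{j\le2n/k}\Big|\sum_{i=1}^j\big(\xi_i-\me\{\xi_i\,|\,\cF_{i-1}\}\big)\Big|
>\delta n\Big\}\le2\exp(-c\delta^2n/k^2).$$
\end{lemma}

\begin{proof}
Let $0\le\theta\le c_0k^{-2}$ with $c_0$ small. Let $y_j$ be the logarithm of
the moment generating function, at $\theta$, of the size of generations $1$ to
$j$. Then $y_0=0$ and $y_{j+1}=\log\sum_lp(l)e^{l(\theta+y_j)}$. By induction on
$j<k$ we have $y_j\le2j\theta$ and $y_{j+1}\le y_j+\theta+Ck^2\theta^2$. It
follows that $\me\{e^{\theta Z}-1-\theta Z\}\le Ck^3\theta^2$, and hence
$$\me\{e^{\pm\theta\xi_i}\,|\,\cF_{i-1}\}\le
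\exp\big(\pm\theta\,\me\{\xi_i\,|\,\cF_{i-1}\}+Ck^3\theta^2\big).$$
The maximal inequality for nonnegative supermartingales bounds the probability
by $2\exp(-\theta\delta n+2Ck^2\theta^2n)$. Take $\theta$ to be a small
multiple of $\delta/k^2$.
\end{proof}

Assume \eqref{scale}, fix $\delta,\eps\in(0,1/2)$, and let
$k=\lceil\eps R^2\rceil$. From now on $c$ and $C$ depend only on $p$ and $q$.
Call an event \emph{negligible} if its $\prob_n$-probability is at most a
polynomial in $n$ times $\exp(-c\delta^2\eps^{-2}a_n)$. For given $\delta$ we
can choose $\eps$ to make this rate exceed any prescribed number. Put
$$F(x)=\sum_{i=1}^NG_k(x-Y_i).$$
Partition $\Z^d$ into cubes of side $\lfloor\zeta R\rfloor$, and let $\bar F$
be obtained by averaging $F$ over each cube. By Lemma~\ref{green} we can fix
$\zeta=\zeta(\delta,\eps)>0$ such that, whenever $N\le2n/k$,
\begin{equation}\label{smooth}
\|F-\bar F\|_1\le\delta n,\qquad\|F-F(\cdot+y)\|_1\le\delta n\ \mbox{ for }|y|\le2\zeta R.
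\end{equation}
Fix a smooth probability density $g$ supported in $\{|y|\le\zeta\}$. For a
function $U$ on $\Z^d$ put $\hat U(y)=U(\lfloor Ry\rfloor)$.

\begin{lemma}\label{compare}
Let $\mathcal U_n$ be a deterministic family of polynomially many functions
$U:\Z^d\to[0,1]$, including the constant $1$. Outside a negligible event we
have $\sum F=Nk\le2n$, and the following hold.
\begin{itemize}
\item[(i)] For $U\in\mathcal U_n$, both $\sum_vU(X(v))$ and
$n\la\hat U*g,L_X\ra$ are within $3\delta n$ of $\sum_xU(x)F(x)$.
\item[(ii)] If $R^d=o(n)$ and $|\cR|\le R^d$, then
$\sum_{x\notin\cR}F(x)\le3\delta n$.
\item[(iii)] If $d\ge5$ and $R^d=n$, then
$\big||\cR|-\sum_x(1-e^{-\kappa F(x)})\big|\le C\delta n$.
\end{itemize}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{conc} polynomially many times. The choice $\xi_i=Z_i$ gives
$N\le2n/k$, since $\sum_{i\le N}Z_i=n-1$ and $\me Z_i=k$.

(i) The choice $\xi_i=\sum_xU(x)Z_i(x)$ gives the first estimate, with error
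$\delta n+1$. Apply it also to $x\mapsto\hat U*g(x/R)$. This function is an
average of translates of $U$ by lattice vectors of length at most $2\zeta R$.
So the second estimate follows from \eqref{smooth}.

(ii) Put $D=\delta n/R^d$ and
$\xi_i=\sum_{x\notin\cR_{i-1}}\min(Z_i(x),D)$. Each site contributes for at
most one $i$, so $\sum_{i\le N}\xi_i\le D|\cR|\le\delta n$. By \eqref{second}
and the inequality $\min(z,D)\ge z-z^2/D$, for $i\le N$,
$$\me\{\xi_i\,|\,\cF_{i-1}\}\ge\sum_{x\notin\cR}G_k(x-Y_i)-Ck\Gamma_k/D.$$
Hence $\sum_{x\notin\cR}F(x)\le2\delta n+Cn\Gamma_k/D$. It remains to note that
$\Gamma_kR^d=o(n)$. This is our assumption if $d\ge5$, and follows from
\eqref{scale} if $d\le4$.

(iii) Let $\mathcal S_n$ be the set of functions
$s:\Z^d\to\{0,\delta,2\delta,\ldots\}$ that are constant on cubes, vanish for
$|x|>Cn$, and have $\sum s\le2n$. A cube has about $\zeta^dn$ sites. So these
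functions are bounded and are nonzero on boundedly many cubes, and
$\mathcal S_n$ has polynomial size. The random function
\begin{equation}\label{sdef}
s=\delta\lfloor\kappa\bar F/\delta\rfloor
\end{equation}
belongs to $\mathcal S_n$ whenever $N\le2n/k$.

Put $\Phi_i(x)=\sum_{j\le i}h_k(x-Y_j)$, which is $\cF_{i-1}$-measurable, and
$e_y(t)=\min(1,e^{t-y})$. For each $s\in\mathcal S_n$ apply Lemma~\ref{conc} to
$$\xi_i=\sum_{x\in\cR_i\setminus\cR_{i-1}}e_{s(x)}(\Phi_i(x)),\qquad
\me\{\xi_i\,|\,\cF_{i-1}\}=\sum_{x\notin\cR_{i-1}}e_{s(x)}(\Phi_i(x))\,h_k(x-Y_i).$$
Let $t_x=\Phi_i(x)$, where $i$ is the first block to visit $x$ if $x\in\cR_N$,
and $i=N$ otherwise. For fixed $x$, the terms in the conditional expectations
form a Riemann sum for $\int_0^{t_x}e_{s(x)}(t)\,dt$. Its error is at most
$\sum_{i\le N}h_k(x-Y_i)^2$, and these errors add up to at most
$N\Gamma_k=o(n)$. So, outside a negligible event, for all $s\in\mathcal S_n$,
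\begin{equation}\label{mart}
\Big|\sum_x\Psi_x(s(x))\Big|\le2\delta n,\quad\mbox{where }
\Psi_x(y)=\1_{\cR_N}(x)\,e_y(t_x)-\int_0^{t_x}e_y(t)\,dt.
\end{equation}
Whether or not $x$ is visited, direct evaluation gives
$$\Psi_x(\Phi_N(x))=\1_{\cR_N}(x)-\big(1-e^{-\Phi_N(x)}\big).$$
On $[0,\infty)$ the function $\Psi_x$ has Lipschitz constant at most
$\1_{\cR_N}(x)+\min(1,\Phi_N(x))$. Lemma~\ref{green} gives
$\|\Phi_N-\kappa F\|_1=o(n)$. Hence, for $s$ as in \eqref{sdef},
$$\sum_x\big|\Psi_x(s(x))-\Psi_x(\Phi_N(x))\big|\le
\delta\Big(|\cR|+\sum_x\Phi_N(x)\Big)+2\|\kappa\bar F-\Phi_N\|_1\le6\delta n.$$
Combine this with \eqref{mart}, and replace $\Phi_N$ by $\kappa F$ at a cost of
$o(n)$.
\end{proof}

\subsection{Proof of Theorem~\ref{ball}}\label{s-ball}

\begin{lemma}\label{constant}
We have $0<r_d<\infty$, and $\chi$ is the minimum of $I$ over probability
measures on the closed ball of volume one.
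\end{lemma}

\begin{proof}
Let $\lambda(r)$ be the corresponding minimum for the ball of radius $r$. Then
$\lambda(r)=\lambda(1)r^{-4}<\infty$. Put $\lambda_0=\alpha^2/(2\sigma^2)$. The
minimax theorem, with $u$ replaced by $\alpha u/\sigma^2$, gives
$$\lambda(r)=\lambda_0\sup_{u\in C_c^\infty}\ \min_{|x|\le r}\,(-\Delta u-u^2)(x).$$
Local existence for \eqref{ode} gives $r_d>0$. If $r<r_d$, a solution of
\eqref{ode}, cut off beyond $r$, shows that $\lambda(r)\ge\lambda_0$. In
particular $r_d<\infty$.

Conversely, suppose that $\lambda(r)>\lambda_0$. Then $-\Delta u=u^2+1$ has a
smooth supersolution on the closed ball of radius $r$. Any constant below it is
a subsolution. Monotone iteration from this constant, with the same constant as
boundary value, converges to a solution, see \cite[Section 9.3]{Ev10}. All
iterates are radial, so the solution satisfies \eqref{ode} and $r\le r_d$.
Hence $\lambda(r_d)=\lambda_0$, and $\lambda(\omega_d^{-1/d})=\chi$.
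\end{proof}

Take $R=b_n^{1/d}$, which satisfies \eqref{scale}. If $B$ is an open ball of
volume less than one, then $RB$ contains at most $b_n$ lattice points. Apply
Lemma~\ref{lower} to a dilation of the minimiser in Lemma~\ref{constant} that
is supported in $B$. Letting the dilation factor tend to one proves the lower
bound.

For the upper bound fix $\delta$, and take $\eps$ so small that negligible
events have rate greater than $\chi$. Let $\mathcal U_n$ consist of $1$ and the
indicators of all unions of cubes that have at most $R^d/(1-\sqrt\delta)$ sites
and lie within distance $Cn$ of the origin. Each union has boundedly many
cubes, so $\mathcal U_n$ has polynomial size.

Suppose that $|\cR|\le b_n$ and that the conclusions of Lemma~\ref{compare}
hold. Let $U$ be the indicator of the union of those cubes in which $\cR$ has
density at least $1-\sqrt\delta$. Then $U\in\mathcal U_n$. By part (ii) and
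\eqref{smooth},
$$\sqrt\delta\sum_x(1-U(x))F(x)=\sqrt\delta\sum_x(1-U(x))\bar F(x)
\le\sum_{x\notin\cR}\bar F(x)\le4\delta n.$$
Part (i) now gives $\la\hat U*g,L_X\ra\ge1-C\sqrt\delta$. Let $B_\delta$ be the
closed ball of volume $1/(1-\sqrt\delta)$. Use Lemma~\ref{uniform} with
$W=\1_{B_\delta}$, and a union bound over $U$. This yields
$$\limsup_{n\to\infty}\frac1{a_n}\log\prob_n\{|\cR|\le b_n\}\le
-\min\Big(\chi,\ \inf\big\{I(\mu):\mu(B_\delta)\ge1-C\sqrt\delta\big\}\Big).$$
As $\delta\downarrow0$, any vague limit of measures satisfying this constraint
is a probability measure on $B_0$. Compactness of $\cM$, lower semicontinuity
of $I$ and Lemma~\ref{constant} show that the right side tends to $-\chi$. This
proves Theorem~\ref{ball}.

To obtain Corollary~\ref{dv}, apply the theorem with $b_n=tn^{d/(d+4)}$ for
fixed $t>0$. Split the values of $|\cR|\,n^{-d/(d+4)}$ into finitely many short
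intervals and one half-line, on which the factor $e^{-\theta|\cR|}$ is already
small enough. The limit is $-\min_{t>0}(\theta t+\chi t^{-4/d})$, which is the
stated value.

\subsection{Proof of Theorem~\ref{cheese}}\label{s-cheese}

Let $\psi(t)=t-1+e^{-t}$. On $[0,\infty)$ this function is increasing and
$1$-Lipschitz, with $\psi(t)\le\min(t,t^2/2)$.

\begin{lemma}\label{Jlem}
The function $J$ is finite, positive and continuous on $(0,\kappa)$, and
\begin{equation}\label{Jalt}
J(b)=\inf\Big\{I(f):\ f\ge0,\ \int f\le1,\ \int\psi(\kappa f)\ge\kappa-b\Big\}.
\end{equation}
The infimum in \eqref{Jdef} is unchanged if $f$ is required to be continuous
and compactly supported, with $\int(1-e^{-\kappa f})<b$.
\end{lemma}

\begin{proof}
For $\int f=1$ the constraints in \eqref{Jdef} and \eqref{Jalt} agree. Missing
mass can be added at arbitrarily small cost, and this increases
$\int\psi(\kappa f)$. Hence \eqref{Jalt} holds. A regular density of small
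radius shows that $J(b)<\infty$. For $D>0$ we have
$\psi(\kappa f)\le Df/2+(f-D)_+$. Taking $D=\kappa-b$ in Lemma~\ref{rate}(i)
gives $J(b)>0$.

For $\tau>1$, the dilation $f_\tau$ lowers $\int(1-e^{-\kappa f})$ by
\begin{equation}\label{gain}
\int\Big[(1-e^{-\kappa f})-\tau^{-1}(1-e^{-\tau\kappa f})\Big]dx,
\end{equation}
and the integrand is positive wherever $f>0$. Also
$f\mapsto\int(1-e^{-\kappa f})$ is continuous in $L^1$. So
Lemma~\ref{rate}(ii) gives the last assertion. Since $J$ is non-increasing,
this implies left continuity.

For right continuity, consider probability densities with $I(f)\le J(b)+1$ and
$\int\psi(\kappa f)\ge(\kappa-b)/2$. These include the near-minimisers for all
$b'$ slightly above $b$. The set $\{f<D_1\}$ contributes at most $D_1/2$ to
$\int\psi(\kappa f)$, and $\{f>D_2\}$ contributes at most $2\int(f-D_2/2)_+$.
By Lemma~\ref{rate}(i) we can fix $0<D_1<D_2$ such that every such $f$ has mass
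at least $(\kappa-b)/4$ on $\{D_1\le f\le D_2\}$. Then \eqref{gain} is bounded
below by a positive number that does not depend on $f$. Thus
$J(b)\le\tau^{4/d}J(b')$ for $b'$ close enough to $b$. Let $\tau\downarrow1$.
\end{proof}

Take $R=n^{1/d}$, so that $a_n=n^{(d-4)/d}$ and \eqref{scale} holds. Put
$\beta(s)=1-(1+s)e^{-s}$. Comparing $\psi$ with its tangent at $s$ gives, for
$s,t\ge0$,
\begin{equation}\label{tangent}
0\le\psi(t)-\big[(1-e^{-s})t-\beta(s)\big]\le\tfrac12(t-s)^2.
\end{equation}
The middle expression is $1$-Lipschitz in $t$. By Lemma~\ref{compare}(i) and
(iii), outside a negligible event,
\begin{equation}\label{deficit}
\Big|\,\kappa n-|\cR|-\sum_x\psi(\kappa F(x))\Big|\le C\delta n.
\end{equation}

\emph{Lower bound.} Let $f$ be a continuous, compactly supported probability
density with $I(f)<\infty$ and $\int\psi(\kappa f)>\kappa-b$. Put
$V=1-e^{-\kappa f}$. By Theorem~\ref{ldp}, the event
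$\{\la V,L_X\ra>\int Vf-\delta\}$ has probability at least
$\exp(-(I(f)+o(1))a_n)$. For small $\eps$, this remains true after a negligible
event is removed. Use \eqref{tangent} with $s=\kappa f(x/R)$ and
$t=\kappa F(x)$, and Lemma~\ref{compare}(i) with $U=V(\cdot/R)$. On the
remaining event we get
$$\frac1n\sum_x\psi(\kappa F(x))\ge\kappa\int Vf-\int\beta(\kappa f)-C\delta
=\int\psi(\kappa f)-C\delta.$$
For small $\delta$, \eqref{deficit} now gives $|\cR|\le bn$. Optimising over
$f$ by Lemma~\ref{Jlem} proves the lower bound.

\emph{Upper bound.} Fix a small $\delta$, and take $\eps$ so that negligible
events have rate greater than $J(b)$. Let $\mathcal U_n$ consist of $1$ and the
functions $1-e^{-s}$ with $s\in\mathcal S_n$. Suppose that $|\cR|\le bn$ and
that the conclusions of Lemma~\ref{compare} hold. Take $s$ from \eqref{sdef}
and put $U=1-e^{-s}$. Since $(\kappa\bar F-s)^2\le\delta\bar F$, the bounds
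\eqref{tangent} and \eqref{smooth} give
$$\sum_x\psi(\kappa F(x))\le\kappa\sum_xU(x)F(x)-\sum_x\beta(s(x))+2\delta n.$$
With \eqref{deficit} and Lemma~\ref{compare}(i), this yields
\begin{equation}\label{linear}
\kappa\la\hat U*g,L_X\ra\ge\kappa-b-C\delta+\frac1n\sum_x\beta(s(x)).
\end{equation}
As $\mathcal S_n$ has polynomial size, it suffices to bound the probability of
\eqref{linear} uniformly over deterministic $s\in\mathcal S_n$.

List the nonzero values of $s$, one for each cube, in decreasing order. This
list belongs to a finite set that does not depend on $n$, so we may fix it. Let
$s^*$ be the upper semicontinuous, radially non-increasing function that takes
these values on successive shells of volume $\zeta^d$ and vanishes elsewhere.
Then $n^{-1}\sum_x\beta(s(x))\to\int\beta(s^*)$, and $\hat U$ lies in the class
$\mathcal V$ of Lemma~\ref{uniform} for $W=1-e^{-s^*}$. Suppose that
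$\mu\in\cM$ has finite rate and density $f$, and that
$$\kappa\la W,\mu\ra\ge\kappa-b-C\delta+\int\beta(s^*).$$
Then $\int\psi(\kappa f)\ge\kappa-b-C\delta$ by \eqref{tangent}, and so
$I(\mu)\ge J(b+C\delta)$ by \eqref{Jalt}. Lemma~\ref{uniform} therefore gives
$$\limsup_{n\to\infty}\frac1{a_n}\log\prob_n\{|\cR|\le bn\}\le-J(b+C\delta).$$
Since $J$ is continuous, letting $\delta\downarrow0$ completes the proof of
Theorem~\ref{cheese}.

\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{99}

\bibitem{ADJ13} L.~Addario-Berry, L.~Devroye and S.~Janson.
Sub-Gaussian tail bounds for the width and height of conditioned Galton-Watson
trees. {\it Ann. Probab.} 41 (2013), 1072--1087.

\bibitem{AHJ21} O.~Angel, T.~Hutchcroft and A.~J\'arai.
On the tail of the branching random walk local time.
{\it Probab. Theory Related Fields} 180 (2021), 467--494.

\bibitem{AS24} A.~Asselah and B.~Schapira.
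On the intersection of critical percolation clusters and other tree-like random
graphs. Preprint (2024).

\bibitem{ASS23} A.~Asselah, B.~Schapira and P.~Sousi.
Local times and capacity for transient branching random walks. Preprint (2023).

\bibitem{AN72} K.B.~Athreya and P.E.~Ney.
{\it Branching processes.} Springer (1972).

\bibitem{BBH01} M.~van den Berg, E.~Bolthausen and F.~den Hollander.
Moderate deviations for the volume of the Wiener sausage.
{\it Ann. of Math.} 153 (2001), 355--406.

\bibitem{Bo90} E.~Bolthausen.
On the volume of the Wiener sausage. {\it Ann. Probab.} 18 (1990), 1576--1582.

\bibitem{BDG03} J.~Bouttier, P.~Di Francesco and E.~Guitter.
Random trees between two walls: exact partition function.
{\it J. Phys. A} 36 (2003), 12349--12366.

\bibitem{BLL74} H.J.~Brascamp, E.H.~Lieb and J.M.~Luttinger.
A general rearrangement inequality for multiple integrals.
{\it J. Funct. Anal.} 17 (1974), 227--237.

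\bibitem{CS04} P.~Chassaing and G.~Schaeffer.
Random planar lattices and integrated superBrownian excursion.
{\it Probab. Theory Related Fields} 128 (2004), 161--212.

\bibitem{DMS05} A.~Dembo, P.~M\"orters and S.~Sheffield.
Large deviations of Markov chains indexed by random trees.
{\it Ann. Inst. H. Poincar\'e Probab. Statist.} 41 (2005), 971--996.
Numbering refers to the arXiv version of 2003.

\bibitem{DZ96} A.~Dembo and O.~Zeitouni.
Large deviations for random distribution of mass.
In {\it Random discrete structures}, Springer (1996), 45--53.

\bibitem{DV79} M.D.~Donsker and S.R.S.~Varadhan.
On the number of distinct sites visited by a random walk.
{\it Comm. Pure Appl. Math.} 32 (1979), 721--747.

\bibitem{Ev10} L.C.~Evans.
{\it Partial differential equations.} Second edition, Amer. Math. Soc. (2010).

\bibitem{Fa53} K.~Fan.
Minimax theorems. {\it Proc. Nat. Acad. Sci. USA} 39 (1953), 42--47.

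\bibitem{Ja12} S.~Janson.
Simply generated trees, conditioned Galton-Watson trees, random allocations and
condensation. {\it Probab. Surv.} 9 (2012), 103--252.

\bibitem{LL10} G.F.~Lawler and V.~Limic.
{\it Random walk: a modern introduction.} Cambridge University Press (2010).

\bibitem{LL15} J.-F.~Le Gall and S.~Lin.
The range of tree-indexed random walk in low dimensions.
{\it Ann. Probab.} 43 (2015), 2701--2728.

\bibitem{LL16} J.-F.~Le Gall and S.~Lin.
The range of tree-indexed random walk.
{\it J. Inst. Math. Jussieu} 15 (2016), 271--317.

\bibitem{Ph11} P.~Phetpradap.
{\it Intersections of random walks.} PhD thesis, University of Bath (2011).

\end{thebibliography}

\end{document}
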